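\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cor}[pro]{Corollary}
\def\H{{\mathbb H}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\G{{\cal G}}
\def\X{{\cal X}}
\def\V{{\cal V}}
\def\L{{\cal L}}
\def\O{{\cal O}}
\def\g{{\mathfrak g}}
\def\vol{\operatorname{vol}}
\def\Ad{\operatorname{Ad}}
\def\bs{\backslash}

\begin{document}
\title{Failure of Periodic Approximation for Packings of the Hyperbolic Plane and of Hyperbolic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a simple polygon in the hyperbolic plane whose optimal packing density is strictly greater than the supremum of the densities of its periodic packings. We also show that for every $n\ge 2$ and $\epsilon>0$ there is a body in hyperbolic $n$-space whose optimal density exceeds $1-\epsilon$, although each of its periodic packings has density less than $\epsilon$. Hence, in every dimension, there is a body for which the periodic measures are not dense among the isometry-invariant measures on packings. This answers a question of Bowen.
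\end{abstract}

\section{Introduction}

A \emph{body} is a compact connected set that is the closure of its interior. In Euclidean space, periodic packings by any given body come arbitrarily close to the optimal density. One cuts a large cube out of a dense packing and repeats it, and the loss along the boundary is negligible.

In hyperbolic space $\H^n$ boundaries are never negligible, and even the definition of optimal density takes care. Bowen and Radin [BoR1, BoR2] define it by maximizing, over isometry-invariant random packings, the probability that the origin is covered. A periodic packing, meaning one that is invariant under a lattice, determines such a random packing. Bowen [Bow] proved that for disks of any radius in $\H^2$ the periodic measures are dense among the invariant ones. So the optimal density of disks can be found by looking only at surfaces of finite area. He expected his argument to cover convex bodies, and he asked [Bow, section 7, question 1]:

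\begin{quote}
For an arbitrary body $B\subset\H^n$, can every invariant measure on packings by $B$ be approximated by periodic measures?
\end{quote}

We show that the answer is no for every $n\ge2$. The failure is as large as it could be, since the optimal density can be near $1$ while all periodic densities are near $0$ (theorem \ref{main}). In the plane there is even a counterexample that is a simple polygon (theorem \ref{polygon}). Our bodies are far from convex. We do not settle the question for balls in higher dimensions, which is raised in [Bow] and again in [BMP].

Earlier aperiodicity results concern whether an optimum is \emph{attained}. For all but countably many radii no periodic ball packing is optimal [BoR1], and there are tiles of $\H^2$ with no periodic tiling [MaM, Goo]. These results leave open whether the optimal density is \emph{approached} by periodic packings. In the plane there is a good reason to expect that it is: over a finite alphabet, invariant random colorings of free groups [Bow] and of surface groups [BoT] are limits of periodic ones. To get around this, we make the packing store real numbers exactly.

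The proofs go as follows. Our body has joints with no clearance. Two neighboring copies can move relative to each other in exactly one way, and the state of the joints gives a copy a real label. The labels of neighbors differ by one of two M\"obius maps that generate a free group. In a periodic packing there are finitely many labels, so the joints can form very few cycles, and many neighbors must be missing. On the other hand, the two maps almost preserve the uniform measure on an interval. This yields an invariant random packing in which almost no neighbor is missing.

Section 3 deduces the theorems from four propositions. These concern labels (section 4), the construction of a connected body with prescribed joints (section 5) and the joints themselves (section 6).

Several ideas are borrowed. Kari [Kar] obtained aperiodic tiles by simulating maps without periodic points. Abrahamsen, Miltzow and Seiferth [AMS] encode real variables by sliding polygons, in the tradition of Kempe's linkages. Allen and Iacono [AlI] let small shifts of identical polygons represent discrete states. Holding a body in place by contacts whose normals positively span is the classical principle of form closure (see [MSS]).

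\section{The Framework}

Let $G=Isom^+(\H^n)$, let $\g$ be its Lie algebra of Killing fields with some norm, and let $\O\in\H^n$ be an origin. Two sets \emph{overlap} if their intersection has nonempty interior. A packing by $B$ is a collection of nonoverlapping copies $gB$ with $g\in G$. The density of a $G$-invariant probability measure on packings is the probability that $\O$ is covered. It equals the expected integral, over the covered set, of any compactly supported continuous function with integral $1$. So it is weak* continuous. We let $D(B)$ be its supremum, and we let $D_{per}(B)$ be the supremum of the densities of periodic packings.

By Selberg's lemma, a periodic packing is invariant under a torsion-free lattice $\Lambda$. This lattice permutes the copies freely. So the packing can be listed without repetition as $\{gB: g\in\G\}$, where $\Lambda\G=\G$, and its density is $|\Lambda\bs\G|\vol(B)/\vol(\Lambda\bs\H^n)$. If $\X\subset G$ is $\Lambda$-invariant and $T$ is a compact set of positive volume whose translates $xT$, $x\in\X$, are disjoint, it follows that
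\begin{equation}\label{upper}
\text{density}\le \frac{|\Lambda\bs\G|}{|\Lambda\bs\X|}\cdot\frac{\vol(B)}{\vol(T)}.
\end{equation}

We fix a closed orientable manifold $M=\Gamma\bs\H^n$ and a retraction $\pi$ of $\Gamma$ onto a free subgroup $F=\langle a,b\rangle$ of rank $2$. For $n\ge3$ these exist by Lubotzky's theorem [Lub] that some closed hyperbolic $n$-manifold group maps onto a nonabelian free group. For $n=2$ we take
\[
\Gamma=\langle a,b,c,d \mid aba^{-1}b^{-1}cdc^{-1}d^{-1}\rangle,\qquad \pi(c)=b,\quad \pi(d)=a.
\]
In this case we triangulate the usual octagon by the five diagonals from the vertex $aba^{-1}b^{-1}cd$. This gives a one-vertex triangulation of $M$, whose oriented edges represent a symmetric set $S\subset\Gamma$ of $18$ elements. The Cayley graph with edges $\{v,vs\}$, $s\in S$, triangulates the plane. So $S$ is cyclically ordered, and $s^{-1}s'\in S$ when $s$ and $s'$ are consecutive.

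Suppose that $\{vu_vB: v\in\V\}$ is a random packing, where $\V\subset\Gamma$ and the $u_v$ lie in a compact subset of $G$. Suppose that the law of $(\V,(u_v))$ is invariant under a finite index subgroup $\Gamma'<\Gamma$, and that each $v\in\Gamma$ belongs to $\V$ with probability at least $1-\epsilon$. Averaging over $G/\Gamma'$ as in [Bow, section 5] gives a $G$-invariant measure with at least $(1-\epsilon)/\vol(M)$ copies per unit volume. Therefore
\begin{equation}\label{lower}
1\ge D(B)\ge(1-\epsilon)\vol(B)/\vol(M).
\end{equation}

Choose the upper half-space model so that $\infty$ has trivial stabilizer in $\Gamma$ and $0\notin\Gamma\infty$. Let $u(x)=\exp(xY)$, $Y\neq 0$, be a one-parameter group of horizontal translations, and put $Y_\gamma=\Ad(\gamma)Y$.

\begin{lem}\label{indep}
If $\gamma_1,\gamma_2,\gamma_3\in\Gamma$ are distinct then $Y_{\gamma_1},Y_{\gamma_2},Y_{\gamma_3}$ are linearly independent.
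\end{lem}

\begin{proof}
On the sphere at infinity, $Y_\gamma$ vanishes to second order at $\gamma\infty$. Use coordinates in which $\gamma_1\infty,\gamma_2\infty,\gamma_3\infty$ are $z_0,\infty,0$. Then $Y_{\gamma_2}$ is a nonzero constant field. The field $Y_{\gamma_3}$ is homogeneous quadratic and is nonzero at $z_0$, so its derivative at $z_0$ is nonzero. Given a linear relation, differentiating at $z_0$ shows that the third coefficient vanishes. Evaluating at $z_0$ then shows that the second does.
\end{proof}

Affine notions always refer to the projective (Klein) model. A \emph{site} is a point $p\in\H^n$ together with affine coordinates $(y,z)\in\R^{n-1}\times\R$ centered at $p$. Its \emph{box} of size $r$ is $R=\{|y_i|\le r,\ |z|\le r\}$. Write $|y|=\sum|y_i|$. A \emph{contact} in $R$ is a pair $(C,C')$ of subsets of $R$, each the closure of its connected interior, such that
\begin{align*}
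R\cap\{z\le-|y|-r/2\}&\subset C\subset\{z\le r/2\},\\
R\cap\{z\ge|y|+r/2\}&\subset C'\subset\{z\ge -r/2\}.
\end{align*}
An isometry $h$ \emph{fits} the contact if $C$ and $hC'$ do not overlap. A \emph{joint} is a finite set of contacts, and $h$ fits the joint if it fits all of them.

\section{Results}

We prove the following.

\begin{thm}\label{main}
For every $n\ge2$ and $\epsilon>0$ there is a body $B\subset\H^n$ with $D(B)>1-\epsilon$ and $D_{per}(B)<\epsilon$. If $n\ge3$ then $B$ can be taken to be semialgebraic with connected interior.
\end{thm}

\begin{cor}
For every $n\ge2$ there is a body in $\H^n$ for which the convex hull of the periodic measures is not dense in the space of invariant measures on packings.
\end{cor}

\begin{thm}\label{polygon}
There is a constant $c_0>0$ such that for every $\epsilon>0$ there is a simple polygon $B\subset\H^2$ with $D(B)>1-\epsilon$ and $D_{per}(B)\le 1-c_0$.
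\end{thm}

The corollary follows from theorem \ref{main} and the continuity of density. The difference between random and periodic packings comes from the next statement, which is proved in section 4.

\begin{pro}\label{labels}
Let $\phi_a,\phi_b\in PSL_2(\R)$ freely generate a free group.
\begin{enumerate}
\item Suppose that $\phi_a$ and $\phi_b$ each change the uniform probability measure on an interval $I$ by at most $\eta$ in total variation. Then there is an $F$-invariant random function $x:F\to I$, with uniformly distributed values, such that each equation $x(wt)=\phi_t(x(w))$, where $w\in F$ and $t\in\{a,b\}$, fails with probability at most $\eta$.
\item Let $V$ be a finite set with two partially defined injections $v\mapsto va$ and $v\mapsto vb$. Suppose $x:V\to\R\cup\{\infty\}$ satisfies $x(vt)=\phi_t(x(v))$ whenever $vt$ is defined. Then $vt$ is defined for at most $|V|$ pairs $(v,t)$.
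\end{enumerate}
\end{pro}

Section 5 shows how to build contacts into a single body.

\begin{pro}\label{assembly}
Fix $\epsilon>0$, finitely many sites $p_j$ that are distinct modulo $\Gamma$, and elements $s_j\in\Gamma-\{1\}$. Let $R_j$ be the boxes of a sufficiently small size $r$. Given $L>0$ and a neighborhood $N$ of $1\in G$, there are a compact set $A$ and a neighborhood $U$ of $1$ such that, for all contacts $(C_j,C_j')$ in $R_j$, the set
\[
B=A\cup\bigcup_j\,(C_j\cup s_j^{-1}C_j')
\]
has the following properties.
\begin{enumerate}
\item $\vol(B)\ge(1-\epsilon)\vol(M)$.
\item If $d(\O,g\O)\le L$ and $gB$ does not overlap $B$, then $g\in N\gamma$ for some $\gamma\in\Gamma-\{1\}$.
\item Let $\gamma\in\Gamma-\{1\}$ and $k\in U^{-1}\gamma U$. Then $kB$ does not overlap $B$, provided that $ks_j^{-1}$ fits $(C_j,C'_j)$ whenever $s_j=\gamma$, and $k^{-1}s_j^{-1}$ fits $(C_j,C'_j)$ whenever $s_j=\gamma^{-1}$.
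\item If $n\ge3$, or if $n=2$ and all $s_j\in S$, then $A$ is a finite union of $n$-simplices and $B$ is a body with connected interior.
\item Let $n=2$. Let $K$ be a finite union of sets $k(I_0)$, where $k$ is an analytic path in some $U^{-1}\gamma U$ with $\gamma\ne1$, and $I_0\subset\R$ is compact and nowhere dense. Then $B$ can be enlarged, within its $1$-neighborhood, to a body for which 3 holds for all $k\in K$.
\end{enumerate}
\end{pro}

Let $\{gB:g\in\G\}$ be a packing by this set, or by a set containing it. We call $g'\in\G$ a \emph{$\gamma$-neighbor} of $g\in\G$ if $g'\ne g$, $d(g\O,g'\O)\le L$ and $g^{-1}g'\in N\gamma$. Only finitely many $\gamma$ can occur. So if $N$ is small enough in terms of $L$, which we always assume, part 2 has the following consequences. The element $\gamma$ is unique and is not $1$, and $g$ is a $\gamma^{-1}$-neighbor of $g'$. If $g'\neq g''$ are an $s$-neighbor and an $s'$-neighbor of $g$ with $d(g'\O,g''\O)\le L$, then $g''$ is an $s^{-1}s'$-neighbor of $g'$, and in particular $s\ne s'$. Note also that if $g'$ is an $s_j$-neighbor of $g$ then $g^{-1}g's_j^{-1}$ fits $(C_j,C_j')$.

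Section 6 provides two kinds of joints. In both propositions the sites can be chosen to be distinct modulo $\Gamma$ and to avoid any given countable set. Several joints can therefore be used together in proposition \ref{assembly}.

\begin{pro}\label{curved}
Let $h_\theta(x)\in G$ be analytic near $(\theta,x)=(0,0)$ and rational in $x$, with $h_0(0)=1$ and $h_0'(0)\ne0$. Let $\delta>0$. There are finitely many sites with the following property. For all small $r$ there are $\delta'>0$, a neighborhood $N$ of $1$ and, for each small $\theta$, a semialgebraic joint in the boxes of size $r$ such that
\begin{enumerate}
\item $h_\theta(x)$ fits the joint if $|x|<\delta'$;
\item if $h\in N$ fits the joint then $h=h_\theta(x)$ with $|x|<\delta$.
\end{enumerate}
\end{pro}

In the next statement lines are oriented, and the distance between two lines is measured by their endpoints.

\begin{pro}\label{straight}
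Let $n=2$ and let $Z_1,\dots,Z_m\in\g$ be distinct. For each $i$, let $\L_i$ be a finite set of pairs $(\ell_\sigma,\ell'_\sigma)$ of lines depending on $\sigma>0$. Assume that $\ell_\sigma$ is within $O(\sigma)$ of a fixed line and that $\exp(\sigma Z_i)\ell'_\sigma$ is within $O(\sigma^2)$ of $\ell_\sigma$. Say that $h$ has \emph{type} $(i,\delta)$ if
\[
h=\exp(\sigma Z),\qquad |Z-Z_i|<\delta,\qquad h\ell'_\sigma=\ell_\sigma\ \text{ for all pairs in }\L_i.
\]
Let $\delta>0$. There are finitely many sites with the following property. For all small $r$ there are $\delta'>0$, a neighborhood $N$ of $1$ and, for each small $\sigma$, a polygonal joint in the boxes of size $r$ such that
\begin{enumerate}
\item for each $i$, every $h$ of type $(i,\delta')$ fits the joint;
\item if $h\in N$ fits the joint then $h$ has type $(i,\delta)$ for some $i$.
\end{enumerate}
\end{pro}

It is important that the boxes and $N$, and hence $A$ and $U$, do not depend on $\theta$ or $\sigma$. We now deduce the two theorems.

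\begin{proof}[Proof of theorem \ref{main}]
Let $0<\epsilon<1/2$. Fix a closed ball $T$ about $\O$ whose $\Gamma$-translates are disjoint. Choose $m$ so that $2^{1-m}\vol(M)/\vol(T)<\epsilon$. Let $E_j$ be the set of words of length at most $j$ in $F$, and let
\[
L=2\max_{\gamma\in E_{2m}}d(\O,\gamma\O)+\operatorname{diam}(T)+1.
\]

\emph{The body.} Let $F$ act on the right on $\R\cup\{\infty\}$ by
\[
x\cdot a=x+\theta,\qquad x\cdot b=\frac{x}{1+\theta x},
\]
and let $\Gamma$ act through $\pi$. These two maps freely generate a free group when $\theta=2$ (Sanov's theorem), and hence whenever $\theta$ is transcendental. We will take $\theta$ to be small and transcendental. For $s\in\Gamma$ define
\[
k_s(x)=u(x)^{-1}\,s\,u(x\cdot s).
\]
Suppose that $s,t,st\in E_{4m}$ and $s,t\ne1$. The equation $k_s(x)k_t(y)=k_{st}(z)$ can be rewritten as
\[
\exp\big((z-x)Y\big)\,\exp\big((x\cdot s-y)Y_s\big)\,\exp\big((y\cdot t-z\cdot st)Y_{st}\big)=1.
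\]
An immersion is locally injective. So by lemma \ref{indep} there is a $\delta>0$ such that, for $|\theta|,|x|,|y|,|z|<\delta$,
\begin{equation}\label{triangle}
k_s(x)k_t(y)=k_{st}(z)\quad\Longrightarrow\quad y=x\cdot s,\ \text{ and } z=x \text{ if } st\ne1.
\end{equation}
For the same reason, $k_s$ is injective on $(-\delta,\delta)$. We also take $\delta$ small in terms of $L$ and $T$.

When $\theta=0$, the path $k_s(x)s^{-1}$ passes through $1$ with derivative $Y_s-Y\ne0$. Apply proposition \ref{curved} to $h_\theta(x)=k_s(x)s^{-1}$ for each $s\in E_{4m}-\{1\}$. Assign the element $s$ to the contacts of the resulting joint, and let $B$ be given by proposition \ref{assembly}.

\emph{A dense random packing.} Fix an interval $I$ about $0$ so short that $u(I)\subset U$ and $I\subset(-\delta',\delta')$ for every joint. Let $\Gamma_0\supset E_{4m}$ be a finite set containing every $\gamma$ for which $uB$ and $\gamma u'B$ can come within distance $2$ of each other, with $u,u'\in u(I)$. It can be chosen independently of $\theta$. Let $I_0\subset I$ be compact and nowhere dense, with relative measure greater than $1-\epsilon/2$.

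As $\theta\to0$, part 1 of proposition \ref{labels} applies with $\eta\to0$. Put $x_v=x(\pi(v))$ and
\[
\V=\{v\in\Gamma:\ x_v\in I_0 \text{ and } x_{vs}=x_v\cdot s \text{ for all } s\in\Gamma_0\}.
\]
Fix $\theta$ so small that each $v$ lies in $\V$ with probability at least $1-\epsilon$. If $n=2$, enlarge $B$ to a body by part 5 of proposition \ref{assembly}, taking $K$ to be the union of the sets $k_s(I_0)$ with $s\in\Gamma_0-\{1\}$.

Consider the copies $vu(x_v)B$ with $v\in\V$. For $s\in\Gamma_0$, the relative position of the copies at $v$ and $vs$ is $k_s(x_v)$. So all joints fit, and these copies form a packing. By (\ref{lower}), $D(B)\ge(1-\epsilon)^2$ and $\vol(B)\le2\vol(M)$.

\emph{Periodic packings are sparse.} Let $\G$ and $\Lambda$ describe a periodic packing. If $g'$ is an $s$-neighbor of $g$ with $s\in E_{4m}$, then $g^{-1}g'=k_s(x)$ for a unique $x$ with $|x|<\delta$. By (\ref{triangle}), this number is the same for all $s$-neighbors of $g$ with $s\in E_{2m}$. Call it $x(g)$, and put $x(g)=0$ if there are no such neighbors. Let $\hat g=g\,u(x(g))^{-1}$. If $g'$ is an $s$-neighbor of $g$ with $s\in E_{2m}$, the case $st=1$ of (\ref{triangle}) gives
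\begin{equation}\label{exact}
x(g')=x(g)\cdot s,\qquad \hat g'=\hat g s.
\end{equation}

Suppose that $\hat gfT$ meets $\hat g'f'T$, where $f,f'\in E_m$. If $g=g'$ then $f=f'$. Otherwise $g'$ is a $\gamma$-neighbor of $g$ for some $\gamma$, and $(\hat gf)^{-1}\hat g'f'$ is close to $f^{-1}\gamma f'\in\Gamma$. Since $\delta$ and $N$ are small and the $\Gamma$-translates of $T$ are disjoint, $\gamma=ff'^{-1}$. So by (\ref{exact}),
\[
\hat gf=\hat g'f'\quad\text{and}\quad x(g)\cdot f=x(g')\cdot f'.
\]
The case $f=f'=1$ also shows that $g\mapsto\hat g$ is injective.

Let $\X_j=\{\hat gf: g\in\G,\ f\in E_j\}$. We have shown that the translates of $T$ by distinct elements of $\X_m$ are disjoint, so $\Lambda\bs\X_m$ is finite. We have also shown that $\hat gf\mapsto x(g)\cdot f$ is a well-defined labeling of this set. For $j<m$, right multiplication by $a$ and by $b$ maps $\Lambda\bs\X_j$ injectively into $\Lambda\bs\X_{j+1}$ and respects the labels. Part 2 of proposition \ref{labels} gives
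\[
2\,|\Lambda\bs\X_j|\le|\Lambda\bs\X_{j+1}|.
\]
Hence $|\Lambda\bs\X_m|\ge2^m|\Lambda\bs\G|$, and (\ref{upper}) yields
\[
D_{per}(B)\le2^{1-m}\vol(M)/\vol(T)<\epsilon.
\]
Since $\epsilon$ is arbitrary, the theorem follows.
\end{proof}

For the polygon we use only joints that slide along lines. Some copies will stay still and serve as guides for the others.

\begin{proof}[Proof of theorem \ref{polygon}]
\emph{The mechanism.} Let $\iota:\Gamma\to(\Z/2)^4$ be abelianization modulo $2$, with kernel $\Gamma'$. We call $\iota(v)$ the \emph{role} of $v$. We call $v$ a \emph{slider} if its role is $0$, $\iota(a)$ or $\iota(b)$, and an \emph{anchor} otherwise. Sliders of role $0$ are \emph{hubs}.

If $s\in S-\{a^{\pm1},b^{\pm1}\}$ then $\iota(s)$ is not in the span of $\iota(a)$ and $\iota(b)$. So every edge between two sliders has the form $\{v,vt\}$, with $v$ a hub and $t\in\{a^{\pm1},b^{\pm1}\}$. In particular, the third vertex of a triangle on such an edge is an anchor.

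Give each slider an oriented line, its \emph{rail}, $\Gamma'$-equivariantly. In the upper half-plane, the rail of $1$ is $(0,\infty)$, and the rail of $t\in\{a,b\}$ is $(\beta_t,\infty)$, where $\beta_t=t^2\infty\in\R-\{0\}$. By equivariance, the rail of $t$ has endpoints $\beta_t=t^2\infty$ and $\infty$ for $t=a^{-1},b^{-1}$ as well.

To each oriented edge $(v,w)$ assign pairs of lines $(\ell,\ell')$ as follows. The assignment is $\Gamma'$-equivariant, and reversing the edge interchanges $\ell$ and $\ell'$.
\begin{itemize}
\item Between two anchors, take two pairs $(\ell_1,\ell_1)$ and $(\ell_2,\ell_2)$, where $\ell_1$ and $\ell_2$ are crossing lines.
\item Between an anchor and a slider with rail $\ell$, take $(\ell,\ell)$.
\item For the edge $(1,t)$ with $t\in\{a^{\pm1},b^{\pm1}\}$, take $\ell=(q_t,\infty)$ and $\ell'=(q'_t,\infty)$. The numbers $q_t,q_t'$ are chosen below.
\end{itemize}
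Call isometries $\tau_v,\tau_w$ \emph{compatible} if $\tau_v\ell=\tau_w\ell'$ for all pairs assigned to $(v,w)$.

Let $\tau_1(z)=\lambda z$ and $\tau_t(z)=\beta_t+\mu(z-\beta_t)$ be translations along the rails of $1$ and $t$. They are compatible exactly when
\[
\mu=\alpha_t(\lambda):=\frac{\lambda q_t-\beta_t}{q'_t-\beta_t}.
\]
In general, the \emph{label} of a translation $\tau_v$ along the rail of a hub $v$ is the number $\lambda$ with $v^{-1}\tau_vv(z)=\lambda z$. For $t\in\{a,b\}$, the slider $t$ lies between the hubs $1$ and $t^2$. If $\tau_t$ has derivative $\mu$ at $\beta_t$, then $t^{-2}\tau_tt^2$ has derivative $1/\mu$ at $\beta_{t^{-1}}$. So, given translations at $1$ and $t^2$ with labels $\lambda$ and $\lambda'$, there is a translation along the rail of $t$ compatible with both only if
\begin{equation}\label{mobius}
\lambda'=\phi_t(\lambda):=\alpha_{t^{-1}}^{-1}\big(1/\alpha_t(\lambda)\big).
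\end{equation}
The converse holds when $\alpha_t(\lambda)>0$.

Consider first the values $q_t=q_t'=2\beta_t$ for $t=a,b$ and $q_t=q'_t=2\beta_t/3$ for $t=a^{-1},b^{-1}$. They give $\alpha_t(\lambda)=2\lambda-1$ and $\alpha_t(\lambda)=3-2\lambda$ respectively, so
\[
\phi_a(\lambda)=\phi_b(\lambda)=\frac{3\lambda-2}{2\lambda-1}.
\]
This map fixes $1$ with derivative $1$. So it changes the uniform measure on $I=[1-\sigma^2,1+\sigma^2]$ by $O(\sigma^2)$.

As the eight numbers $q_t,q_t'$ vary near these values, the four maps $\alpha_t$ vary independently over open sets of affine maps. Hence $(\phi_a,\phi_b)$ varies over an open subset of $PSL_2(\R)^2$. Free pairs are dense in $PSL_2(\R)^2$, because each relation defines a proper analytic subset. For each small $\sigma$ we can therefore choose $q_t,q'_t$ within $\sigma^2$ of the values above so that proposition \ref{labels} applies to $I$ with $\eta=\sigma$.

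\emph{The polygon.} Choose distinct integers $n_i$, one for each role $i$, and put $e_i=u(\sigma n_i)$. We intend the copy at $v$ to have position $\tau_v\,v\,e_{\iota(v)}$. The small shift $e_{\iota(v)}$ records its role.

Let $w=vs$ with $s\in S$, and let $i$ and $j$ be the roles of $v$ and $w$. Write
\[
(\tau_vve_i)^{-1}(\tau_wwe_j)=hs.
\]
Then $\tau_v\ell=\tau_w\ell'$ if and only if $h\ell'_\sigma=\ell_\sigma$, where
\[
\ell_\sigma=e_i^{-1}v^{-1}\ell,\qquad \ell'_\sigma=se_j^{-1}s^{-1}v^{-1}\ell'.
\]
The set $\L_{i,s}$ of these pairs depends only on $i$ and $s$. Put
\[
Z_{i,s}=n_{i+\iota(s)}Y_s-n_iY.
\]
For fixed $s$ these fields are distinct, by lemma \ref{indep}. Moreover $e_i^{-1}se_js^{-1}=\exp(\sigma Z_{i,s}+O(\sigma^2))$. So for each $s\in S$ proposition \ref{straight} provides a joint. We use a small $\delta$ that depends only on the fields $Y_s$.

Let $\epsilon>0$ be small. Fix a compact set $T$ with disjoint $\Gamma$-translates and $\vol(T)\ge(1-\epsilon)\vol(M)$. Take $L$ large in terms of $T$ and $S$, and take $N$ small in terms of $L$ and $T$. Let $B$ be given by proposition \ref{assembly}, with $s$ assigned to the contacts of the joint for $s$. It is a finite union of triangles with connected interior.

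Filling in the bounded components of the complement of $B$ gives a simple polygon $\bar B$. If two copies $B_1,B_2$ of $B$ do not overlap, then neither do $\bar B_1,\bar B_2$. Indeed, the interior of $B_2$ lies in one component of the complement of $B_1$. If this component were bounded we would have $\bar B_2\subset\bar B_1$. Then $\bar B_2=\bar B_1$ by area, and $B_1,B_2$ would overlap along their common outer boundary. So the interior of each copy lies outside the filling of the other, which proves the claim. From now on we write $B$ for $\bar B$.

\emph{A dense random packing.} On each left coset of the free group $\langle a^2,b^2\rangle$ in $\Gamma'$, place an independent copy of the random function from part 1 of proposition \ref{labels}, with $a^2,b^2$ in place of $a,b$. This gives the hubs labels $\lambda_v\in I$ with a $\Gamma'$-invariant law.

For a hub $v$, let $\tau_v$ be the translation with label $\lambda_v$. For $t\in\{a,b\}$, let $\tau_{vt}$ be the translation along the rail of $vt$ that is compatible with $\tau_v$. For anchors, let $\tau_v=1$. Delete the slider $vt$ if $\lambda_{vt^2}\ne\phi_t(\lambda_v)$, which has probability at most $\sigma$.

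All remaining adjacent pairs are compatible, and $v^{-1}\tau_vv$ is within $O(\sigma^2)$ of $1$, uniformly in $v$. So for small $\sigma$ all joints fit, and the remaining copies $\tau_vve_{\iota(v)}B$ form a packing. By (\ref{lower}),
\begin{equation}\label{volB}
D(B)\ge(1-\epsilon)^2,\qquad \vol(B)\le\vol(M)/(1-\epsilon).
\end{equation}

\emph{Recovering the roles.} Let $\G$ and $\Lambda$ describe a periodic packing. If $g'$ is an $s$-neighbor of $g$ with $s\in S$, then $g^{-1}g's^{-1}$ has type $(i,\delta)$ for a unique role $i=i(g,s)$.

Suppose that $g''$ is a $t$-neighbor of $g'$ and an $st$-neighbor of $g$, where $t,st\in S$. Put $j=i(g',t)$ and $k=i(g,st)$. Multiplying the relative positions shows that $Z_{i,s}+\Ad(s)Z_{j,t}-Z_{k,st}=O(\delta+\sigma)$. That is,
\[
(n_k-n_i)Y+(n_{i+\iota(s)}-n_j)Y_s+(n_{j+\iota(t)}-n_{k+\iota(st)})Y_{st}=O(\delta+\sigma).
\]
The coefficients are integers, so they vanish by lemma \ref{indep}. Thus $i(g,st)=i(g,s)$. The same calculation for the two directions of one edge gives $i(g',s^{-1})=i(g,s)+\iota(s)$.

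Call $g$ \emph{complete} if it has an $s$-neighbor $g_s$ for every $s\in S$. Going around the cyclic order of $S$, we see that a complete $g$ has a well-defined role $i$. We put $\hat g=ge_i^{-1}$. If $g_s$ is also complete then its role is $i+\iota(s)$.

\emph{Recovering the labels.} Suppose that $g$ and all the $g_s$ are complete, and that $g$ has the role of a slider $v$. Put $\tau_v=\hat gv^{-1}$ and $\tau_{vs}=\hat g_s(vs)^{-1}$. By the construction of the joints, these isometries are compatible along all sides of the triangles at $v$.

Two consecutive anchors around $v$ have the same isometry. So do the two anchors on either side of a neighboring slider $w$, since their isometries agree on the distinct oriented rails of $v$ and $w$. Hence all anchors around $v$ have the same isometry $\tau_*$, and $\tau_*^{-1}\tau_v$ is a translation along the rail of $v$. If $v$ is a hub, let $\lambda(g)$ be its label. This number does not depend on the choice of $v$, and it is $\Lambda$-invariant.

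A \emph{step} is a passage to an $s$-neighbor with $s\in S$. Suppose that $g$ is a hub and that everything within three steps of it is complete. Let $g''$ be reached from $g$ by two $t$-steps, where $t\in\{a,b\}$. Adjacent sliders share an anchor, so $\tau_*$ is the same for the three sliders on this path. By (\ref{mobius}),
\[
\lambda(g'')=\phi_t(\lambda(g)).
\]

\emph{Counting.} Let $V=\Lambda\bs\G$, let $\nu$ be the number of incomplete elements of $V$, and let $Q=19^5$. Call an element \emph{deep} if everything within five steps of it is complete. At most $Q\nu$ elements are not deep. Let $\nu_1$ be the number of deep hubs.

There are at most $\nu_1+Q\nu$ complete hubs. Apply part 2 of proposition \ref{labels} to those that have labels. The two injections, defined on the deep hubs, are given by two $a$-steps and by two $b$-steps. We get $2\nu_1\le\nu_1+Q\nu$, so there are at most $2Q\nu$ complete hubs. Every deep element is within four steps of one of them. Therefore
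\[
|V|\le Q\nu+2Q^2\nu\le3Q^2\nu.
\]
So for some $s\in S$, at least $\kappa|V|$ elements have no $s$-neighbor, where $\kappa=1/(54Q^2)$.

Let $\X$ consist of $\G$ and the elements $gs$ for which $g$ has no $s$-neighbor. Suppose that $gfT$ meets $g'f'T$, with $f,f'\in\{1,s\}$ and $(g,f)\ne(g',f')$. As in the previous proof, $g'$ is then an $ff'^{-1}$-neighbor of $g$. This is impossible if $f=f'$, and otherwise it is excluded by the definition of $\X$. So these translates are disjoint and $|\Lambda\bs\X|\ge(1+\kappa)|V|$. By (\ref{upper}) and (\ref{volB}),
\[
D_{per}(B)\le\frac1{(1+\kappa)(1-\epsilon)^2}.
\]
For small $\epsilon$ this is at most $1-\kappa/2$, which proves the theorem.
\end{proof}

\section{M\"obius labelings of the free group}

\begin{proof}[Proof of proposition \ref{labels}]
For part 1, let $X$ be uniform on $I$. For each $t\in\{a,b\}$, a maximal coupling gives a uniform random variable $X_t$ that differs from $\phi_t(X)$ with probability at most $\eta$. Let $x(1)$ be uniform, and extend $x$ outward through the Cayley tree of $F$. When crossing a $t$-edge forward, use the conditional law of $X_t$ given $X$. When crossing it backward, use the conditional law of $X$ given $X_t$. Both marginals of $(X,X_t)$ are uniform, so the law of this Markov chain does not change when the starting vertex is moved across an edge. It is therefore $F$-invariant, and $(x(w),x(wt))$ has the law of $(X,X_t)$.

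For part 2, form the graph on $V$ with a $t$-edge from $v$ to $vt$ whenever $vt$ is defined. This graph immerses in a wedge of two circles. So its fundamental group at any vertex $v$ embeds in the free group $\langle\phi_a,\phi_b\rangle$. The image fixes $x(v)$. Point stabilizers in $PSL_2(\R)$ are solvable, so the image is trivial or cyclic. Each component of the graph therefore has at most as many edges as vertices.
\end{proof}

\section{Assembling a body}

In this section we prove proposition \ref{assembly}. We first place finitely many convex pieces, which we call \emph{islands}, and then we connect them by wires. At every stage, all $\Gamma$-translates of all islands will be pairwise disjoint.

\emph{Islands.} The first island is a small simplex $A_0$ that avoids the orbits $\Gamma p_j$. We give it distinct edge lengths, so that it has no symmetries. The boxes $R_j$ are also islands. We take $r$ so small that their total volume is less than $\vol(A_0)$ and less than $\epsilon\vol(M)/2$. We may assume that $N$ is open and that $hA_0$ overlaps $A_0$ for all $h\in N$.

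Let $J$ be the union of the $\Gamma$-translates of these islands. If $gA_0\subset J$ then, being connected, $gA_0$ lies in one translate. Comparing volumes gives $gA_0=\gamma A_0$, so $g=\gamma\in\Gamma$. Thus for $g\notin\Gamma$ the interior of $gA_0$ contains a point outside the closed set $J$. The set
\[
\{g\in G: d(\O,g\O)\le L\}-N\Gamma
\]
is compact. So there are finitely many points outside $J$ such that, for every $g$ in this set, one of them is interior to $gA_0$. This remains true if the points are moved slightly, so we may assume that they are distinct modulo $\Gamma$.

Add a tiny simplex around each of these points as a new island. Part 2 now holds for any set containing the simplicial islands. The rest of $M$ is open, so we can add finitely many more simplices until the simplicial islands have total volume at least $(1-\epsilon)\vol(M)$. This gives part 1.

\emph{Wires.} Let $c_j$ and $c_j'$ be the points $(0,-r)$ and $(0,r)$ of $R_j$. The complement of all translates of the islands is connected. So there are polygonal arcs that run from distinct points of $\partial A_0$ to each of the other simplicial islands, to each $c_j$, and to each $s_j^{-1}c'_j$, and that meet the translates of the islands only at their endpoints. Let $W$ be their union. If $n\ge3$, general position makes the images of these arcs in $M$ embedded and disjoint. If $n=2$, it leaves finitely many transverse crossings, away from the corners and endpoints.

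When $n=2$ and all $s_j\in S$, the crossings can be avoided. Draw the following model in $M$, using the one-vertex triangulation. Put a small disk around the vertex. For each $j$, draw a parallel copy of the edge $s_j$ with a small disk at its midpoint. For each remaining simplicial island, draw a short whisker from the central disk that ends in a small disk. The model has no crossings. Lift the central disk to the vertex $1$, and lift the other disks along the arcs leaving it.

There is an isotopy of $M$ whose lift carries these lifted disks onto the corresponding islands. To obtain it, shrink all the disks, slide them one at a time along paths in the required homotopy classes that avoid the others, and expand them again. We may also arrange that the arcs from $1$ and from $s_j$ meet the $j$th box at $c_j$ and $c_j'$ respectively. Polygonal approximations to the transported arcs are the required wires.

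\emph{The case without crossings.} Let $A$ be the union of the simplicial islands and a thin polyhedral neighborhood of $W$. The sets $C_j$ and $C_j'$ contain fixed neighborhoods of $c_j$ and $c_j'$ in $R_j$. So $B$ has connected interior, which gives part 4. By construction, for $\gamma\in\Gamma$,
\begin{itemize}
\item $\gamma A$ misses $A$ and $R_j\cap\{z\le r/2\}$ unless $\gamma=1$;
\item $\gamma A$ misses $R_j\cap\{z\ge-r/2\}$ unless $\gamma=s_j$;
\item $\gamma R_i$ misses $R_j$ unless $\gamma=1$ and $i=j$.
\end{itemize}
These sets are compact and do not depend on the contacts, and only finitely many translates are near any one of them. So there is a neighborhood $U$ with the following property. If $\gamma\ne1$ and $k\in U^{-1}\gamma U$, then $B\cap kB$ is the union of the sets $C_j\cap ks_j^{-1}C'_j$ with $s_j=\gamma$ and the sets $kC_j\cap s_j^{-1}C'_j$ with $s_j=\gamma^{-1}$. This gives part 3. No enlargement is needed for part 5.

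\emph{The case with crossings.} Now let $A$ be the union of the simplicial islands and $W$ itself. Then $B$ is connected. We choose $U$ as before. The set $B\cap kB$ has finitely many additional points, at which a segment of $W$ crosses a segment of $kW$, and $W$ meets no other part of $kB$. So part 3 still holds.

To prove part 5 we may assume that $K=K^{-1}$. Along an analytic path $k(x)$, each crossing point moves analytically on its segment. An analytic function is piecewise strictly monotone or is constant, so it maps $I_0$ to a nowhere dense set. Hence $W-KB$ is dense in $W$. Choose a sequence $w_1,w_2,\dots$ in $W-KB$ that is dense in $W$.

Inductively choose closed disks $\Delta_i$, centered at $w_i$ and of radius at most $1/i$, such that
\[
\Delta_i\cap K(B\cup \Delta_1\cup\dots\cup \Delta_i)=\emptyset.
\]
To see that this is possible, note that for $j<i$ we have $\Delta_j\cap KB=\emptyset$, and so $w_i\notin K\Delta_j$. Thus $w_i$ is outside the compact set $K(B\cup\Delta_1\cup\dots\cup\Delta_{i-1})$, which contains $Kw_i$. Any sufficiently small radius will therefore do.

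The set $B^*=B\cup\bigcup_i\Delta_i$ is compact and connected, and it is the closure of its interior. For $k\in K$ we have $B^*\cap kB^*=B\cap kB$. This proves part 5. \qed

\section{Joints}

Throughout this section $P$ denotes the cone $\{z\ge|y|\}$ in the coordinates of a site.

\begin{proof}[Proof of proposition \ref{curved}]
Let $Z_0=h_0'(0)$, and let $\mathfrak m$ be a complement to $\R Z_0$ in $\g$. Consider the functionals $Z\mapsto\omega(Z(p))$, where $Z_0(p)\ne0$ and $\omega$ is a nonzero covector at $p$ that annihilates $Z_0(p)$.

Their common kernel is $\R Z_0$. Indeed, a Killing field in this kernel equals $fZ_0$ on an open set where $Z_0\ne0$. The Killing equation says that the symmetric product of $df$ with the $1$-form dual to $Z_0$ is zero, so $f$ is locally constant. A Killing field is determined by its restriction to an open set.

Choose finitely many of these functionals that restrict to a basis of $\mathfrak m^*$, together with their negatives. This gives $p_j$, $\omega_j$ and $c>0$ such that
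\begin{equation}\label{span}
\min_j\ \omega_j(Z(p_j))\le-c|Z|\quad\text{for all } Z\in\mathfrak m.
\end{equation}
After decreasing $c$, this survives small changes of $(p_j,\omega_j)$ that keep $\omega_j(Z_0(p_j))=0$. So the $p_j$ can be placed as required.

At $p=p_j$ choose coordinates with $dz=\omega_j$ and $Z_0(p)=\partial/\partial y_1$. Near $p$ and for small $\theta$, the curve $x\mapsto h_\theta(x)p$ lies on a hypersurface $z=f_\theta(y_1)$. The function $f_\theta$ is semialgebraic, it is jointly analytic in $(\theta,y_1)$, and $f_0(0)=f_0'(0)=0$. For small $r$, and then small $\theta$, we have $|f_\theta|\le r/2$ and $|f'_\theta|\le1/4$ on $[-r,r]$. Put
\[
\Phi_j=z-f_\theta(y_1),\qquad C=R\cap\{\Phi_j\le0\},\qquad C'=R\cap P.
\]
For $h$ near $1$, the polytope $hC'$ has a vertex at $hp$ and lies in $hp+\{z\ge|y|/2\}$. So $h$ fits this contact if and only if $\Phi_j(hp_j)\ge0$. Since $\Phi_j(h_\theta(x)p_j)=0$, part 1 follows.

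By the inverse function theorem, for small $\theta$ every $h$ near $1$ has the form $\exp(Z)h_\theta(x)$ with $Z\in\mathfrak m$. Here $(x,Z)\to0$ as $(\theta,h)\to(0,1)$. The function $\Phi_j(\exp(Z)h_\theta(x)p_j)$ is smooth in $(\theta,x,Z)$ and vanishes when $Z=0$. So it equals $\omega_j(Z(p_j))+o(|Z|)$ as $(\theta,x,Z)\to0$. By (\ref{span}), it is negative for some $j$ unless $Z=0$. This proves part 2.
\end{proof}

\begin{proof}[Proof of proposition \ref{straight}]
We use contacts of two kinds. After magnification by $1/\sigma$, each will look like a translate of $P$ facing a closed polygonal set $\Omega$, which is a translate of $-P$, possibly with its tip cut off. Such a set satisfies $\Omega-P=\Omega$. So if $v\notin\Omega$ then $v+P$ is disjoint from $\Omega$. Since $P\cap(-P)=\{0\}$, the two sets remain disjoint when their vertices and the directions of their sides are changed slightly. We refer to this as \emph{separation}.

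\emph{Contacts that enforce $h\ell'_\sigma=\ell_\sigma$.} Fix $i$ and a pair in $\L_i$, and let $\ell$ be the limit of $\ell_\sigma$. A nonzero Killing field has at most one zero in $\H^2$. So we can choose three points of $\ell$ at which $Z_k-Z_i$ is nonzero for all $k\ne i$.

At each of these points $p$, choose coordinates in which $\ell=\{z=0\}$ and the $z$-axis is parallel to none of the vectors $(Z_k-Z_i)(p)$. Let $z$ be positive on one side of $\ell$ at the two outer points, and on the other side at the middle point. After multiplying the coordinate $y$ by a large constant, none of these vectors lies in
\[
\Omega=\{z\le0,\ |y|\le1-z\}.
\]
Let $p'$ be the point of $\ell'_\sigma$ nearest to $p$, so that $p'=p+O(\sigma)$. Let $q=\exp(\sigma Z_i)p'$, which is within $O(\sigma^2)$ of $\ell_\sigma$. Define $C'=R\cap(p'+P)$. Let $C$ be the part of
\[
R\cap\big(q+\{|y|\le\sigma-z\}\big)
\]
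that lies on or below $\ell_\sigma$. For small $\sigma$ this is a contact.

If $h=\exp(\sigma Z)$ with $Z$ bounded, then
\[
(hp'-q)/\sigma=(Z-Z_i)(p)+O(\sigma).
\]
Moreover $hC'$ lies in a cone with vertex $hp'$ whose sides have directions within $O(\sigma)$ of those of $P$. So there is a $\delta_0>0$ such that the following hold for small $\sigma$.
\begin{itemize}
\item If $|Z-Z_k|<\delta_0$ for some $k\ne i$, then $h$ fits, by separation.
\item If $|Z-Z_i|<\delta_0$, then $hp'$ is near the middle of the side of $C$ that lies on $\ell_\sigma$. So $h$ fits if and only if $hp'$ is on or above $\ell_\sigma$.
\end{itemize}
Suppose that $|Z-Z_i|<\delta_0$. The three points $hp'$ are collinear. If $h$ fits all three contacts, the outer two points lie in one closed half-plane bounded by $\ell_\sigma$, and the middle point lies in the other. So all three lie on $\ell_\sigma$. Thus $h$ fits the three contacts if and only if $h\ell'_\sigma=\ell_\sigma$.

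We do this for all $i$ and all pairs in $\L_i$. We may assume that $\delta<\delta_0$.

\emph{Contacts that confine $Z$.} For a site $p$ and a translate $\Omega$ of $-P$, put $C=R\cap\sigma\Omega$ and $C'=R\cap P$. We only use choices for which no $Z_i(p)$ lies in $\Omega$. By separation, $\exp(\sigma Z)$ fits such a contact if $\sigma$ is small and $Z$ is close enough to some $Z_i$.

If $Z^*$ differs from every $Z_i$, choose $p$ so that $Z^*(p)\ne Z_i(p)$ for all $i$. We can then take $\Omega$ to be a thin cone that contains $Z^*(p)$ in its interior and contains no $Z_i(p)$. If $Z^*$ is a unit vector, choose $p$ and coordinates so that $Z^*(p)$ points along the negative $z$-axis, and place the vertex of $\Omega$ far down that axis. Then $Z(p)$ lies in $\Omega$, at a depth comparable to $|Z|$, for all large $Z$ with direction near $Z^*$.

The complement of the open $\delta$-balls about the $Z_i$ becomes compact when we add the sphere at infinity of $\g$. So there are finitely many pairs $(p_j,\Omega_j)$ and a $c>0$ with the following property. For each $Z$ in this complement, there is a $j$ such that $\Omega_j$ contains the disk of radius $c(1+|Z|)$ about $Z(p_j)$. After decreasing $c$, this survives small changes of the $p_j$, so they can be placed as required.

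Now let $N$ be the exponential of a small ball in $\g$, and write $h\in N$ as $\exp(\sigma Z)$. Then
\[
(hp_j-p_j)/\sigma=Z(p_j)+O(|\sigma Z|\,|Z|).
\]
If $N$ is small enough, independently of $\sigma$, then the error term is less than $c(1+|Z|)$ and $hp_j$ is interior to $R_j$. Suppose that $Z$ is not within $\delta$ of any $Z_i$. Then for some $j$ the vertex $hp_j$ of $hC'_j$ is interior to $C_j$, so $h$ does not fit.

The two kinds of contacts together give part 2. They also give part 1 when $\delta'$ is small.
\end{proof}

\section{Questions}

\begin{enumerate}
\item Convex bodies: Our joints hold two copies together with no clearance, and two convex bodies cannot be held in this way. So the method gives no information about convex bodies, and in particular about balls. For which $n$ is $D(B)=D_{per}(B)$ for every convex body $B\subset\H^n$?

\item The size of the gap: The planar bodies of theorem \ref{main} can cross one another at isolated points, which polygons cannot do. What is the infimum of $D_{per}(B)/D(B)$ over simple polygons? We have made no attempt to optimize $c_0$.

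\item Tiles: The joints need a little empty space in which to move. Is there a body in $\H^2$ with $D(B)=1$ and $D_{per}(B)<1$?

\item Computation: Theorem \ref{polygon} shows that a search through periodic packings need not converge to the optimal density of a polygon. Is there any algorithm that approximates $D(B)$ to a prescribed accuracy for polygons $B\subset\H^2$ with algebraic vertices?
\end{enumerate}

\end{document}
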